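\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\FF{\mathcal F}\def\B{\mathcal B}\def\la{\lessapprox}
\def\cf{{\rm cf}}\def\hi{{\rm hi}}\def\even{{\rm even}}\def\odd{{\rm odd}}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}

\title{Elliptic curves of Szpiro ratio below $7/3$, ordered by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove, unconditionally, the asymptotic predicted by Watkins for the elliptic curves $E/\Q$ of bounded conductor whose height is at most $C(E)^\kappa$, for any $1<\kappa<7/3$. We also count the curves with $|j(E)|\le C(E)^{1/3}$ for which the ratio of minimal discriminant to conductor is cubefree. Shankar, Shankar and Wang treated $\kappa<7/4$ and squarefree ratios, for curves with $j$-invariant of logarithmic size and good reduction at $2$ and $3$. In both of our families, the average rank is bounded.
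\end{abstract}

\section{Introduction}

Call $(A,B)\in\Z^2$ \emph{minimal} if no prime $p$ satisfies both $p^4\mid A$ and $p^6\mid B$. An elliptic curve $E$ over $\Q$ has exactly one model $y^2=f(x)=x^3+Ax+B$ with $(A,B)$ minimal. We denote its conductor by $C=C(E)$, and set
\[
\Delta:=|4A^3+27B^2|,\qquad H:=\max\{4|A|^3,27B^2\}.
\]
The minimal discriminant satisfies $|\Delta_{\min}|\asymp\Delta$, and $H/\Delta\asymp1+|j(E)|$.

Watkins \cite{Wa} predicts that the number of curves with $C<X$ is asymptotic to an explicit multiple of $X^{5/6}$. Fouvry--Nair--Tenenbaum \cite{FNT} give a lower bound of this order, and Duke--Kowalski \cite{DK} give the upper bound $O(X^{1+\epsilon})$. Shankar, Shankar and Wang \cite{SSW} confirm the prediction for two families of curves having good reduction at $2$ and $3$ and $|j|\ll\log\Delta$. In one family $\Delta_{\min}/C$ is squarefree, and in the other $|\Delta_{\min}|<C^\kappa$ with $\kappa<7/4$. Large $j$-invariants are studied, in the ordering by discriminant, by Young \cite{Yo} and Chan--Koymans \cite{CK}.

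Recently Jeong, Oh and Park \cite{JOP} deduced Watkins' full prediction from Vojta's conjecture with truncated counting function, a proof of which has been announced by OpenAI. Their conclusion covers every $\kappa$. We use neither that conjecture nor the abc conjecture.

We consider the families
\begin{align*}
\FF_\kappa&:=\{E/\Q: H(E)\le C(E)^\kappa\},\\
\FF_\cf&:=\{E/\Q:\Delta_{\min}(E)/C(E)\text{ is cubefree},\ |j(E)|\le C(E)^{1/3}\}.
\end{align*}
For $(A,B)\in\Z_p^2$ with nonzero discriminant, let $\iota_p$ be the $p$-part of $\Delta/C$. Given a set $\Sigma_p$ of Kodaira symbols for each $p$, let $U_p\subset\Z_p^2$ consist of the pairs which are minimal at $p$ and have symbol in $\Sigma_p$. Define
\[
\mathfrak c(\Sigma):=\Vol\{(A,B)\in\R^2:\Delta<1\}\prod_p\int_{U_p}\iota_p^{5/6}\,dA\,dB .
\]
We write $\mathfrak c$ when all symbols are allowed; this is the constant of \cite{JOP} for the family of all curves. We write $\mathfrak c_\cf$ when the allowed fibers are those with at most three components. By Ogg's formula, this is the cubefree condition.

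\begin{theorem}\label{main}
Let $1<\kappa<7/3$. Then
\[
\#\{E\in\FF_\kappa:C(E)<X\}\sim\mathfrak c\,X^{5/6},\qquad
\#\{E\in\FF_\cf:C(E)<X\}\sim\mathfrak c_\cf\,X^{5/6}.
\]
\end{theorem}

Theorem \ref{large} is a version with local conditions. It contains both asymptotics of \cite[Theorem 1.1]{SSW}, and extends the second from $\kappa<7/4$ to $\kappa<7/3$. Szpiro ratios up to $3$ are allowed in $\FF_\cf$. We do not reach all $\kappa$, as is conjectured in \cite{SSW}. Our bounds stop at $7/3$, for instance for discriminants of the shape $mn^5$.

Our second result concerns ranks, which are bounded on average in \cite{SSW} for the squarefree family.

\begin{theorem}\label{rank}
Order $\FF_\cf$, or $\FF_\kappa$ with $1<\kappa<7/3$, by conductor. For some $s>0$, the average of $|\Sel_2(E)|^s$ is bounded. Hence the average rank, and every moment of the rank, is bounded.
\end{theorem}

Both theorems come from the following uniformity estimate.

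\begin{theorem}\label{unif}
Let $\kappa<7/3$. There exists $\theta>0$ such that, for all $X,M\ge1$,
\[
\#\{E\in\FF_\kappa\cup\FF_\cf:C(E)<X,\ H(E)>MC(E)\}\ll_\kappa X^{5/6}M^{-\theta}.
\]
\end{theorem}

We now outline the proof. As in \cite{SSW}, a square factor $Q^2$ of $\Delta$ gives an integer cubic polynomial $QT^3+g(T)$. Primes dividing $\Delta$ to an odd power greater than one give a further congruence $q\mid\disc g$. We count these polynomials in three ways.

First, we fix $Q$ and $q$, confine two roots to a short interval, and use Fourier analysis amplified by quadratic twists. For $q=1$, the result is an analogue of bounds of Elkies \cite{El} and Young \cite{Yo} for small values of $x^3-y^2$. Square moduli are also treated by Baier--Browning \cite{BB}.

Second, we fix only $Q/q$ and a divisor of $q$. We view $g/q$ as a Lagrangian plane in a symplectic lattice, and count such planes through their shortest vectors. This step is the main new ingredient. It lets the primes with $p^3\parallel\Delta$ vary freely while the congruences at the other primes are retained.

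Third, we fiber over classes of binary forms. We use cubic forms, following the idea of \cite[\S6.1]{SSW}, and Mordell's quartic forms \cite{Mo}, which also appear in \cite{CK}.

The polynomials are constructed in \S2, and the three counts occupy \S3, \S4 and \S5. We combine them in \S6 to obtain Theorem \ref{unif}, and deduce Theorems \ref{main} and \ref{rank} in \S7.

\medskip\noindent\textbf{Conventions.}
All size parameters lie between $X^{-O(1)}$ and $X^{O(1)}$. We write $U\la V$ if $U\ll_\epsilon X^\epsilon V$ for every $\epsilon>0$. Besides the divisor bound, we use two standard facts.
\begin{itemize}
\item[(F1)] There are $\la1$ integers up to $X^{O(1)}$ composed of the primes dividing a given positive integer of size $X^{O(1)}$. Consequently $\sum_{n\le Y}1/\rad(n)\ll Y^\epsilon$.
\item[(F2)] A symmetric convex planar body of area $W$ contains $O(1+W/\det\Lambda)$ pairwise nonproportional vectors of a lattice $\Lambda$.
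\end{itemize}

\section{Reduction types and cubic polynomials}

All pairs $(A,B)$ below have $\Delta\ne0$. Let $Q\ge1$, and let $q$ be an odd squarefree divisor of $Q$. We say that $(A,B)$ has \emph{level} $(Q,q)$ if, for some $t\in\Z$, the polynomial
\begin{equation}\label{F}
F(T):=\frac{f(QT+t)}{Q^2}=QT^3+g(T),\qquad g(T)=3tT^2+\frac{f'(t)}QT+\frac{f(t)}{Q^2},
\end{equation}
has integer coefficients and $q\mid\disc g$. The level is \emph{primitive} if, in addition, $g$ is nonzero modulo every prime dividing $q$. These conditions are preserved by integer translations of $T$. The polynomial $F$ determines $(A,B)$. We have $|\disc F|=\Delta/Q^2$, and this is divisible by $q$ because $\disc F\equiv9t^2\disc g\pmod Q$.

\subsection{The levels of a small curve}

As in \cite{SSW}, a minimal pair is \emph{small} if no prime $p\ge5$ satisfies both $p^2\mid A$ and $p^3\mid B$. For such a pair and $p\ge5$, put $k_p:=1+v_p(\Delta/C)$ and $Q_p:=p^{\lfloor k_p/2\rfloor}$. Put $q_p:=p$ if $k_p$ is odd and at least $3$, and $q_p:=1$ otherwise. For $p\le3$, put $Q_p:=p^{\max(0,\lfloor v_p(\Delta)/2\rfloor-k_0)}$ and $q_p:=1$, where $k_0$ is a large absolute constant.

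\begin{proposition}\label{level}
A small pair has primitive level $(Q,q)=(\prod Q_p,\prod q_p)$, where both products run over any chosen set of primes. We may choose $t$ so that $p\nmid3t$ if $p\ge5$ and $p^2\mid Q$, and so that $v_p(3t)=O(1)$ if $p\le3$ and $p\mid Q$.
\end{proposition}

\begin{proof}
By the Chinese remainder theorem, it suffices to find $t\in\Z_p$ for each $p\mid Q$. Suppose that $p\ge5$ is a prime of additive reduction. Then either $p\parallel A$, $p^2\mid B$ and $k_p=2$, or $p^2\mid A$, $p^2\parallel B$ and $k_p=3$. In both cases $t=0$ works.

Otherwise take $t=-3B/(2A)$, for which
\[
f'(t)=\frac{4A^3+27B^2}{4A^2},\qquad f(t)=-\frac{B(4A^3+27B^2)}{8A^3}.
\]
If $p\ge5$, then $A$, $B$ and $t$ are units, and both values have valuation $k_p$. For odd $k_p$ we get $g\equiv3tT^2\pmod p$, as required. If $p\le3$, then $v_p(\Delta)$ is large, and minimality forces $v_p(4A^3)=v_p(27B^2)=O(1)$. Both values then have valuation $v_p(\Delta)+O(1)$. Finally, $t\in\Z_p$ since $3t^2=f'(t)-A\in\Z_p$.
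\end{proof}

Let $n_2$ and $n_3$ be the products of the primes $p\ge5$ with $k_p=2$ and $k_p=3$. Let $m_\even$ and $m_\odd$ be the products of those with $k_p\ge4$ even and odd, respectively. Set $Q_\hi:=\prod_{p\nmid n_2n_3}Q_p$. The conductor exponents at $2$ and $3$ are bounded, so
\begin{equation}\label{index}
\Delta\asymp C\,n_2n_3^2\,Q_\hi^2/m_\even\gg C\,n_2n_3^2\,m_\even^3m_\odd^4 .
\end{equation}

\subsection{Localizing the roots}

A pair of level $(Q,q)$ has \emph{size} $(R,D)$, where $R\ge1$, if $H\asymp R^6$ and $\Delta/Q^2\asymp D$. We then set
\[
\eta:=D^{1/2}/R^2,\qquad L:=R\eta=D^{1/2}/R.
\]
Since $\Delta\ll H$, we have $Q\eta\ll R$. For $x\in\R$, define
\[
\B_x(L):=\{c_2(T-x)^2+c_1(T-x)+c_0:\ |c_i|\le L\eta^{1-i}\}.
\]
We say that $F$ is \emph{centered at $x$} if $F-Q(T-x)^3\in\B_x(O(L))$, with a suitable fixed implied constant.

\begin{lemma}\label{center}
Let $S$ be a set of pairs, each with a chosen polynomial \eqref{F} and of size $(R,D)$. Let $S_x$ be the set of integer translates of these polynomials that are centered at $x$. Then $\#S\le\eta^{-1}\int_0^1\#S_x\,dx$.
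\end{lemma}

\begin{proof}
The roots of $f$ sum to zero, so the two largest distances between them are $\asymp R$. The third is therefore $\asymp\Delta^{1/2}/R^2$. Hence $F$ has two roots within $O(\eta)$ of some real number $x_0$, and a third within $O(R/Q)$ of it. As $\eta\ll R/Q$, expanding the product over the roots shows that $F$ is centered at $x$ whenever $|x-x_0|\le\eta$. Now unfold the integral.
\end{proof}

For $v=(v_1,v_2)$, put $h_xv:=(\eta^{-1/2}(v_1-xv_2),\eta^{1/2}v_2)$, so that $h_x\in\SL_2(\R)$. Let $\ell_x\ll1$ be the length of a shortest nonzero vector of $h_x\Z^2$. That vector has $|v_2|\ll\eta^{-1/2}$. For $v_2\neq0$, we have $\sum_{v_1}\int_0^1|h_xv|^{-2}dx=\pi/|v_2|$. Therefore
\begin{equation}\label{ell}
\int_0^1\ell_x^{-2}\,dx\la1+\eta .
\end{equation}
We identify polynomials with binary forms. Then $g\in\B_x(L)$ if and only if the coefficients of $g\circ h_x^{-1}$ are bounded by $L$. In a reduced basis of $h_x\Z^2$, the coefficients of such a $g$ are $O(L\ell_x^2)$, $O(L)$ and $O(L\ell_x^{-2})$. For every $L'>0$, we thus have
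\begin{equation}\label{box}
\#(\B_x(L')\cap\Z^3)\ll1+L'^3+(L'+L'^2)\ell_x^{-2}.
\end{equation}

\section{Fourier coefficients and curves of fixed level}

In this section, we prove the following result.

\begin{theorem}\label{fixed}
For fixed $Q$ and $q$, the number of pairs of level $(Q,q)$ and size $(R,D)$ is
\[
\la\frac D{Rq}+Rq^{1/3}.
\]
\end{theorem}

We begin with the congruence $q\mid\disc g$.

\begin{lemma}\label{cone}
Let $\B$ be a symmetric convex body in the space of real quadratic polynomials. In any translate of $\B$, the number of $g\in\Z^3$ with $q\mid\disc g$ is
$\ll\sum_{d\mid q}q^{-1}d^2\,\#(8\B\cap d\Z^3)$.
\end{lemma}

\begin{proof}
Write the indicator function of $q\mid\disc g$ as $\Phi=\sum_\chi\hat\Phi(\chi)\chi$, summed over the characters of $(\Z/q\Z)^3$. Modulo $p$, the cone $\disc g=0$ is a union of $p+1$ lines, and so has density $1/p$. A nontrivial character is trivial on $j\le2$ of these lines, and its sum over the cone is $p(j-1)$. Hence $|\hat\Phi(\chi)|\le1/(qd)$ when $\chi$ has order $d$.

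We may assume that the translate lies in $g_0+2\B$ with $g_0\in\Z^3$. Let $\mathcal P=4\B\cap\Z^3$, and let $W(g)$ be the number of representations of $g$ as a difference of two elements of $\mathcal P$, divided by $\#\mathcal P$. Then $W$ is supported on $8\B$ and bounded by $1$. On $2\B$ we have $W\ge\#(2\B\cap\Z^3)/\#\mathcal P\gg1$. Moreover $\sum_gW(g)\chi(g)\ge0$ for every $\chi$. Therefore
\[
\sum_gW(g)\Phi(g_0+g)\le\sum_{d\mid q}\frac1{qd}\sum_{\chi^d=1}\sum_gW(g)\chi(g)=\sum_{d\mid q}\frac{d^2}q\sum_{g\in d\Z^3}W(g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Combine Lemmas \ref{center} and \ref{cone} with \eqref{ell} and \eqref{box}, taking $L'\asymp L/d$. The number of pairs is
\begin{equation}\label{unamp}
\la\frac1\eta\Bigl(\frac{L^3}q+q\Bigr)+L+\frac{L^2}q\ll\frac{RL^2}q+\frac{Rq}L+\frac qR ,
\end{equation}
where we used $R\geq1$ and $L\le RL^2/q+q/R$.

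Let $Z\ge1$, and let $z\in[Z,2Z]$ be an integer. Replacing $t$ by $zt$ shows that $(z^2A,z^3B)$ again has level $(Q,q)$. Its size is $(RZ,DZ^6)$, so $L$ becomes $LZ^2$. Each new pair arises $\la1$ times, since $z$ divides its discriminant. We apply \eqref{unamp} to the new pairs and divide by $Z$. The original count is thus
\[
\la\frac{R(LZ^2)^2}q+\frac{Rq}{LZ^2}+\frac qR.
\]
Choose $LZ^2=\max\{L,q^{2/3}\}$. The last term is $O(R)$ because $q^3\mid\Delta$.
\end{proof}

\section{Embedding into the space of Lagrangian planes}

We now allow $q$ to vary.

\begin{theorem}\label{lag}
Fix positive integers $\beta$ and $q_0$, and a real number $q_*\ge1$. Assume that $\eta\le1$. Consider the pairs with $f$ irreducible that have primitive level $(\beta q,q)$ and size $(R,D)$, for some multiple $q\asymp q_*$ of $q_0$. Their number is
\[
\la\frac D{Rq_0}+\frac{R^2}{D^{1/2}}+D^{1/2}+\frac{R^{1/2}D^{1/4}q_*^{1/2}}{q_0}.
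\]
\end{theorem}

In \S4.1, we attach a symplectic lattice to each $x$, and bound the number of its short vectors on average. In \S4.2, we embed the polynomials centered at $x$ into the set of Lagrangian planes of this lattice.

\subsection{Short vectors in a family of symplectic lattices}

Let $\eta\le1$ and $L>0$. Let the integer $\beta\ge1$ and the real number $K>0$ satisfy
\begin{equation}\label{hyp}
\beta K\eta^2\ll1,\qquad KL\gg1.
\end{equation}
For a quadratic form $g$, let $[g]$ be the symmetric matrix with $v\cdot[g]v=2g(v)$. Put $\gamma_x(T):=T^3-(T-x)^3$. For $z=(v,u)\in\Z^2\times\Z^2$, define
\begin{align*}
\|z\|^2&:=K^{-1}|h_xv|^2+K\bigl|h_x^{-\mathsf T}(u+\beta[\gamma_x]v)\bigr|^2,\\
P(z)&:=2\beta v_1^3+v_2\,(u\cdot v).
\end{align*}
This norm is the pullback of the Euclidean norm under a linear map preserving $\omega(z,z'):=v\cdot u'-u\cdot v'$. So $\Z^4$ has covolume $1$, and $\omega$ identifies it isometrically with its dual. By Mahler's transference theorem, the successive minima satisfy $\lambda_1\lambda_4\asymp\lambda_2\lambda_3\asymp1$. The number $N(\mu)$ of vectors with $\|z\|\le\mu$ therefore satisfies
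\begin{equation}\label{N}
N(\mu)\asymp\prod_i\Bigl(1+\frac\mu{\lambda_i}\Bigr)\asymp1+\frac\mu{\lambda_1}+\frac{\mu^2}{\lambda_1\lambda_2}+\frac{\mu^3}{\lambda_1}+\mu^4 .
\end{equation}
Let $N^*(\mu)$ count only the vectors with $P(z)\ne0$. All these quantities depend on $x$. Set $\Omega:=1+L+K^{1/2}$ and $\mu_0:=\Omega^{-1/2}$. By \eqref{hyp}, each of $K^{-1}$, $K^{-1/2}$ and $K\eta$ is $O(\Omega)$.

\begin{lemma}\label{moment}
For $\mu\le\mu_0$, we have $\int_0^1N^*(\mu)\,dx\la\Omega\mu^2$ and $\int_0^1N(\mu)\,dx\la1$.
\end{lemma}

\begin{proof}
Put $r=\mu K^{1/2}$ and $r'=\mu K^{-1/2}\ll1$. Let $n(r)\ll r(1+r)/\ell_x$ be the number of nonzero vectors of length at most $r$ in $h_x\Z^2$. The lattice $h_x^{-\mathsf T}\Z^2$ is a rotation of this one. Hence each $v$ occurs with at most $1+n(2r')$ vectors $u$. By \eqref{ell},
\[
\int_0^1n(r)n(2r')\,dx\la\mu^2(1+r)(1+r')\ll\Omega\mu^2 .
\]
Similarly $v=0$, for which $P=0$, contributes $\la1$. It remains to count, once each, the nonzero $v$ that occur. Those with $v_2=0$ have $1\le|v_1|\le r\eta^{1/2}$, so there are at most $2r^2\eta\ll\Omega\mu^2$ of them.

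Now suppose $v_2\ne0$, and put $V=r\eta^{-1/2}$. Then $|v_2|\le V$ and $|v_1-xv_2|\le V\eta$. We have the identity
\[
P(z)=v_2\,\bigl(v\cdot(u+\beta[\gamma_x]v)\bigr)+2\beta(v_1-xv_2)^3 .
\]
The inner product has absolute value at most $rr'=\mu^2$. Thus
\[
|P(z)|\le\mu^2V(1+2\beta K\eta^2)\ll\mu^2V,\qquad 2\beta v_1^3\equiv P(z)\pmod{v_2}.
\]
For fixed $v_2$, each residue class of $v_1$ modulo $v_2$ contributes at most $2V\eta/|v_2|$ to the integral.

For a given $P\ne0$, the congruence has at most $\gcd(P,v_2)\prod_{p\mid v_2}3$ solutions, as one checks modulo each prime power. Summing over $0<|P|\ll\mu^2V$ gives $\la\mu^2V$ classes. After summing over $v_2$, these contribute $\la\mu^2V^2\eta=K\mu^4\le\Omega\mu^2$.

If $P=0$, then $v_1$ is divisible by $\rad(v_2/\gcd(v_2,2\beta))$. By (F1) and the divisor bound, these vectors contribute $\la V\eta=\mu(K\eta)^{1/2}\ll1$.
\end{proof}

\begin{proposition}\label{energy}
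Let $\rho$ be a fixed constant multiple of $\min\{L^{1/2},(1+L)\lambda_1\}$. Then
\[
\int_0^1\sum_{\|z\|\le\rho,\ P(z)\ne0}\|z\|^{-2}\,dx\la\Omega .
\]
\end{proposition}

\begin{proof}
Split the sum into $O(\log X)$ ranges $\mu/2<\|z\|\le\mu$, with $\mu/\mu_0$ a power of $2$. Lemma \ref{moment} handles $\mu\le\mu_0$. For $\mu_0<\mu\le2\rho$, \eqref{N} gives
\[
\frac{N(\mu)}{\mu^2}\ll\frac{N(\mu_0)}{\mu_0^2}+\frac\rho{\lambda_1}+\rho^2\ll\Omega\,N(\mu_0),
\]
and we apply the second bound of Lemma \ref{moment}.
\end{proof}

\subsection{Proof of Theorem \ref{lag}}

We may assume that some pair is counted, so that $q_0$ is squarefree and $q_0\ll q_*$. Take $K=q_*/L$. Then \eqref{hyp} holds, since $\beta K\eta^2\asymp Q\eta/R$. Let $F=\beta qT^3+g$ be one of our polynomials, centered at $x$, and define
\[
\Pi_F:=\{(v,u)\in\Z^4:\ qu=[g]v\}.
\]
This is a primitive sublattice of rank $2$ on which $\omega$ vanishes. The matrix $[g]$ has rank one modulo each prime dividing $q$, so the projection of $\Pi_F$ to the $v$-plane has index $q$. Hence $\Pi_F$ determines $q$, and then $F$. For nonzero $z\in\Pi_F$, irreducibility gives
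\[
qP(z)=2F(v_1,v_2)\ne0 .
\]

Since $g+\beta q\gamma_x\in\B_x(O(L))$, we have $\|z\|\asymp K^{-1/2}|h_xv|$ on $\Pi_F\otimes\R$. So $\Pi_F$ has covolume $\asymp q/K\asymp L$. Let $z_1,z_2$ be a reduced basis of $\Pi_F$, and let $e\in\Z^4$ have norm $\lambda_1$. The vector $\omega(e,z_2)z_1-\omega(e,z_1)z_2$ lies in $\Pi_F$ and has norm $O(L\lambda_1)$. If it is zero, then $e\in\Pi_F^\perp=\Pi_F$. Thus a shortest vector $z$ of $\Pi_F$ satisfies
\[
\|z\|\le\rho\asymp\min\{L^{1/2},(1+L)\lambda_1\}.
\]
By \eqref{N}, there are $O(1+L^2)$ possibilities for $z$.

Fix the primitive vector $z=(v,u)$. The lattice $z^\perp$ has covolume $\|z\|$, so $z^\perp/\Z z$ has covolume $1$. The plane $\Pi_F$ corresponds to a primitive vector $(v',u')$ of this quotient. That vector has length $O(L/\|z\|)$, and $\det(v,v')=\pm q$. If $v\not\equiv0\pmod p$, then every $v'\in\Z_p^2$ extends to a vector of $z^\perp\otimes\Z_p$. The condition $q_0\mid\det(v,v')$ therefore defines a sublattice of index $q_0/d$, where $d=\gcd(v_1,v_2,q_0)$. By (F2), the number of our polynomials centered at $x$ is
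\begin{equation}\label{perx}
\ll1+L^2+\frac{L^2}{q_0}\sum_{d\mid q_0}\ \sum_{\substack{\|z\|\le\rho,\ d\mid v\\P(z)\ne0}}\frac d{\|z\|^2}.
\end{equation}

In the inner sum put $\tilde z=(v/d,u)$, and use tildes for the objects attached to the parameters $(\beta d,K/d)$. These parameters also satisfy \eqref{hyp}. We have $\|z\|^2=d\|\tilde z\|^2$ and $P(z)=d^2\tilde P(\tilde z)$, and hence $\lambda_1\le d^{1/2}\tilde\lambda_1$. So Proposition \ref{energy} applies to each inner sum. By Lemma \ref{center} and \eqref{perx}, the number of pairs is
\[
\la\frac1\eta\Bigl(1+L^2+\frac{L^3+L^{3/2}q_*^{1/2}}{q_0}\Bigr).
\]
Substituting the values of $\eta$ and $L$ proves the theorem. \qed

\section{Fibering over classes of binary forms}

This section gives bounds that are useful when $n_2$ or $n_3$ is large, and treats the reducible polynomials omitted from \S4.

\begin{theorem}\label{forms}
Consider the small pairs with $C\asymp X$ and $H\asymp R^6$.
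\begin{itemize}
\item[\rm(a)] The number with $n_2\asymp N_2$ is $\la X/N_2+X/R$.
\item[\rm(b)] The number with $n_3\asymp N_3$ and $\Delta\asymp Y$ is $\la YN_3^{-3}(1+N_3/R)$.
\item[\rm(c)] The number with $f$ reducible is $\la X/R+R^2$.
\end{itemize}
\end{theorem}

\subsection{Two lemmas on binary forms}

Let $G_0$ be an integral binary form of degree $3$ or $4$ with distinct roots. A polynomial that is $\SL_2(\Z)$-equivalent to $G_0$ has the form $G(T)=G_0(Tw+w')$ with $\det(w,w')=1$. The primitive vector $w$ determines $G$ up to translation.

\begin{lemma}\label{area}
Consider those $G$ of full degree whose root distances all lie between $X^{-O(1)}$ and $X^{O(1)}$, with one of them $\gg1/W$. Their vectors $w$ lie in $O(\log X)$ symmetric convex bodies of area $O(W)$.
\end{lemma}

\begin{proof}
Factor $G_0=\prod l_i$ into complex linear forms. The root differences of $G$ are $\det(l_i,l_j)/(l_i(w)l_j(w))$. Three of these determine $l_i(w)^2$, so each $|l_i(w)|$ lies in $O(\log X)$ dyadic ranges. For some $i\neq j$, we have $|l_i(w)l_j(w)|\ll W|\det(l_i,l_j)|$. Fixing the range of $|l_i(w)|$ confines $w$ to a region $|l_i|\le r_1$, $|l_j|\le r_2$, of area $\ll r_1r_2/|\det(l_i,l_j)|\ll W$.
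\end{proof}

For a quartic form with coefficients $a_0,\dots,a_4$, we use the invariants $I=12a_0a_4-3a_1a_3+a_2^2$ and $J$ of \cite{BS}.

\begin{lemma}\label{quartic}
There are $O(Y^{1+\epsilon})$ classes of integral binary quartic forms with $I=0$ and $0<|J|\le Y$.
\end{lemma}

\begin{proof}
By reduction theory \cite[\S2]{BS}, each class contains a form with $|a_i|\ll Y^{1/3}r^{i-2}$, where $r\ge1$ is a power of $2$. If there is no rational linear factor, then $a_0a_4\ne0$, and so $r\ll Y^{1/6}$. For each $r$ there are $O(Y)$ triples $(a_1,a_2,a_3)$, and the equation $I=0$ leaves $O(Y^\epsilon)$ pairs $(a_0,a_4)$.

Otherwise we may arrange that $a_0=0$, $a_1\ne0$ and $0\le a_2<3|a_1|$. Then $a_2^2=3a_1a_3$ and $J=a_2^3-27a_1^2a_4$. Write $|a_1|=mn^2$ with $m$ squarefree. Then $mn\mid a_2$ and $m^2n^3\mid J$. The number of triples $(a_1,a_2,J)$, each of which determines the form, is $\ll\sum_{m,n}nY/(m^2n^3)\ll Y$.
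\end{proof}

\subsection{Proof of Theorem \ref{forms}}

(a) Restrict to a dyadic range $m_\even\asymp M$. Apply Proposition \ref{level} using all primes, so that $Q=n_2Q_0$ with $Q_0=n_3Q_\hi$. By \eqref{index}, we have $|\disc F|\asymp X/(N_2M)$. There are $O(X/(N_2M))$ classes of such cubic forms, including the reducible ones \cite{Sh}. Fix a representative $F_0$. Since $n_3m_\odd$ divides $\disc F_0$, (F1) leaves $\la M$ choices for $Q_0$. Fix one of them.

We claim that $w$ lies in one of $\la1$ lattices of index $\gg Q_0$. Suppose that $p\ge5$ and $p\parallel Q_0$. Then $F_0$ is nonzero modulo $p$, and $w$ reduces to one of its at most three roots. For any other $p\mid Q_0$, apply Hensel's lemma to $F(1,y)=Q+3ty+\cdots$, using the last assertion of Proposition \ref{level}. It shows that $w$ agrees with a root of $F_0$ in $\mathbb P^1(\Z_p)$ modulo $p^{v_p(Q_0)}$, with a bounded loss in the exponent when $p\le3$. The claim follows.

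Lemma \ref{area} applies with $W=N_2Q_0/R$. By (F2), there are $\la1+N_2/R$ choices for $w$. Multiplying the three counts proves (a).

\medskip
(b) Use the level $(Q,q)=(n_3,n_3)$. Let
\[
\psi=2ff''-f'^2=3x^4+6Ax^2+12Bx-A^2
\]
be the $3$-division polynomial, and put $G(T)=Q^{-3}\psi(QT+t)$. Then $G'=12F$ and $G(0)=-\disc(g)/Q$. So $G$ is integral and determines $(A,B)$. Its invariants are $I=0$ and $|J|=432\Delta/Q^3$. By Lemma \ref{quartic}, there are $\la Y/N_3^3$ classes. The roots of $\psi$ sum to zero and the largest has size $\asymp R$, so Lemma \ref{area} applies with $W=N_3/R$. Now (F2) gives (b).

\medskip
(c) Translate $f$ to $x(x^2+ux+v)$, with $u,v\in\Z$. Label the nonzero integers $4v$ and $u^2-4v$ as $m_1,m_2$, so that $\rad(m_1)\le\rad(m_2)$. Then $m_1+m_2=u^2$ and $\max|m_i|\asymp R^2$. A prime $p\ge5$ dividing both is additive, so $\rad(m_1)\rad(m_2)\ll X$. Let $M$ be the powerful part of $m_2$. Since the pair is small, $\gcd(m_1,M)=O(1)$.

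Restrict to dyadic ranges $\rad(m_i)\asymp Y_i$, $|m_2|\asymp U$ and $\rad(M)\asymp Y_3$. Then $M\asymp UY_3/Y_2$, and $M\gg Y_3^2$ gives $Y_3\ll U/Y_2$. By (F1), there are $\la Y_1Y_3$ choices for $(m_1,M)$. The congruence $u^2\equiv m_1\pmod M$ has $\la1$ solutions. The inequality $|u^2-m_1|\ll U$ confines $u$ to two intervals of length $O(U/R)$, because either $|m_1|$ or $U$ is $\asymp R^2$. The total is therefore
\[
\la Y_1Y_3\Bigl(1+\frac{Y_2}{RY_3}\Bigr)\ll R^2+\frac XR .
\]
This completes the proof. \qed

\section{Uniformity estimates}

We treat small pairs in \S6.1, and deduce Theorem \ref{unif} in \S6.2.

\subsection{Small curves}

\begin{proposition}\label{core}
Let $\delta=1/360$ and $0\le\sigma\le4/3$. The number of small pairs with $C\asymp X$ and $H\asymp X^{1+\sigma}$ is
\[
\la X^{5/6-\sigma/6}+X^{1/2+\sigma/4}+X^{5/6-\delta}.
\]
\end{proposition}

\begin{proof}
Put $R=X^{(1+\sigma)/6}$. Restrict $n_2,n_3,m_\even,m_\odd$ to dyadic ranges at $X^a,X^b,X^c,X^d$, with $a,b,c,d\geq0$. Errors of $O(1/\log X)$ in the exponents only affect the constants, and we suppress them. By \eqref{index},
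\begin{equation}\label{constraint}
a+2b+3c+4d\le\sigma .
\end{equation}
By parts (a) and (c) of Theorem \ref{forms}, we may assume that $a\le\frac16+\delta$ and that $f$ is irreducible.

For any $i,j\in\{0,1\}$, our pairs have primitive level
\[
(Q,q)=(Q_\hi n_2^in_3^j,\ m_\odd n_3^j),\qquad\text{with }D=X^{1+(1-2i)a+2(1-j)b-c}.
\]
By (F1), there are $\la X^{ia+jb+c+d}$ such levels. We sum Theorem \ref{fixed} over them, and use $c+\frac43d\le\frac13(\sigma-a-2b)$. The count is then $\la X^e$, where $e$ is the larger of
\begin{equation}\tag{${\rm I}_{ij}$}
\frac56-\frac\sigma6+(1-i)a+2(1-j)b,\qquad \frac16+\frac\sigma2+\Bigl(i-\frac13\Bigr)a+\frac23(2j-1)b .
\end{equation}

Alternatively, take $j=1$, and fix only $q_0=m_\odd$ and $\beta=Q_\hi n_2^i/m_\odd$. This can be done in $\la X^{ia+c+d}$ ways. Provided that $\eta\le1$, Theorem \ref{lag} bounds the count by $\la X^e$, where $e$ is the largest of
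\begin{equation}\tag{${\rm II}_i$}
\begin{aligned}
e_1&=\tfrac56-\tfrac\sigma6+(1-i)a,\\
e_2&=-\tfrac16+\tfrac\sigma3+(2i-\tfrac12)a+\tfrac32c+d&&\le-\tfrac16+\tfrac56\sigma+(2i-1)a-b,\\
e_3&=\tfrac12+\tfrac12(a+c)+d&&\le\tfrac12+\tfrac14(\sigma+a-2b),\\
e_4&=\tfrac13+\tfrac\sigma{12}+\tfrac14(a+2b+3c+2d)+\tfrac12ia&&\le\tfrac13(1+\sigma)+\tfrac12ia .
\end{aligned}
\end{equation}
The inequalities follow from \eqref{constraint}. We have $\log_X\eta\le\frac16-\frac\sigma3+(\frac12-i)a$. So $\eta\le1$ when $i=1$ and $\sigma>\frac23$, and also when $i=0$ and $\sigma>1$.

\smallskip
\emph{Case 1: $\sigma\le\frac23$.} Use $({\rm I}_{11})$. Its second entry is at most $\frac16+\frac56\sigma+\frac a3\le\frac79+\delta$.

\smallskip
\emph{Case 2: $\frac23<\sigma\le1+12\delta$.} If $b\le\frac1{30}$, use $({\rm I}_{11})$, whose second entry is at most $\frac45+7\delta$. Otherwise use $({\rm II}_1)$, in which
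\[
e_2\le\tfrac45+11\delta,\qquad e_3\le\tfrac{19}{24}+4\delta,\qquad e_4\le\tfrac34+5\delta .
\]
Each of these bounds is at most $\frac56-\delta$.

\smallskip
\emph{Case 3: $1+12\delta<\sigma\le\frac43$.} Now $\frac56-\frac\sigma6+a\le\frac56-\delta$ and $\frac16+\frac\sigma2\le\frac12+\frac\sigma4$.
\begin{itemize}
\item If $2b\le a$, use $({\rm I}_{01})$. Its second entry is at most $\frac16+\frac\sigma2$.
\item If $a+2b\le\frac23(\sigma-1)$, use $({\rm I}_{00})$. Both entries are at most $\frac16+\frac\sigma2$.
\item Otherwise use $({\rm II}_0)$. Here $e_2\le\frac16+\frac\sigma2$, $e_3\le\frac12+\frac\sigma4$ and $e_4\le\frac79$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{unif}}

We may assume that $\kappa>1$. By dyadic summation, it suffices to bound the number of curves with $C\asymp X$ and $H\asymp MX$. In both families $M\ll X^3$. Hence, when $M>X^{1/50}$, any fixed power saving over $X^{5/6}$ is enough.

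\medskip
\emph{The range $M\le X^{1/50}$.} Fix the positive integer $n=16\Delta/C\ll M$, and let $p^e\parallel n$ with $e\geq1$. For $p\ge5$, the minimal pairs with $\iota_p=p^e$ have density $O(p^{-e-1})$, by \cite[Table 1]{SSW}. For $p\le3$, the minimal pairs with $p^e\mid16\Delta$ have density $O(p^{-e})$, by Hensel's lemma. All these conditions are defined modulo $(6n)^6$.

The region $H\asymp MX$, $\Delta\ll nX$ has area $O(nX^{5/6}M^{-1/6})$. Counting a residue class in it incurs an error of $O((MX)^{1/2})$. The number of curves is therefore
\[
\ll\frac{X^{5/6}}{M^{1/6}}\sum_{n\ll M}\frac{n^\epsilon}{\rad(n)}+M^{14}X^{1/2}\ll\frac{X^{5/6}}{M^{1/7}}.
\]

\medskip
\emph{The family $\FF_\cf$, for $M=X^\sigma>X^{1/50}$.} These pairs are small, since starred fibers have at least five components. Proposition \ref{core} handles $\sigma\le\frac54$, so suppose that $\sigma>\frac54$. Define $a$ and $b$ as before. By Theorem \ref{forms}(a), we may assume that $a\le\frac16+\delta$. We have $\Delta\asymp X^{1+a+2b}$, and the bound on $j(E)$ gives $\sigma\le a+2b+\frac13$. Thus $b\ge\frac{11}{24}-\frac a2$, and Theorem \ref{forms}(b) yields
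\[
\la X^{1+a-b}+X^{5/6+a-\sigma/6}\ll X^{19/24+2\delta}.
\]

\medskip
\emph{The family $\FF_\kappa$, for $M>X^{1/50}$.} Write $(A,B)=(z^2A_0,z^3B_0)$, where $(A_0,B_0)$ is small and $z$ is positive, squarefree and prime to $6$. Let $C_0$ and $H_0$ be the conductor and height of the small curve. Factor $z=z_0z_1z_2$ according as that curve has good, multiplicative or additive reduction. Then
\[
C\asymp C_0z_0^2z_1,\qquad H_0=H/z^6\ll C_0^\kappa.
\]
Restrict to $C_0\asymp X_0\ll X$. Since $z_1z_2\mid C_0$, each small curve gives $\la(X/X_0)^{1/2}$ twists. There are $\la X_0^{5/6}$ small curves, by Proposition \ref{core} and the trivial count for $H_0\le X_0$.

Put $\tau=10^{-3}$. These bounds save a power of $X$ if $X_0\le X^{1-\tau}$. If $X_0>X^{1-\tau}$ and $H_0>X^{1+\tau}$, then Proposition \ref{core} saves a power, because $\kappa<7/3$. In the remaining case, $z^6\gg X^{1/50-\tau}$ and $z_0z_1\ll X^\tau$, so $z_2\gg X^{2\tau}$. As $z_2$ divides both $A_0$ and $B_0$, there are $O(X^{5(1+\tau)/6-2\tau})$ small curves. Each has $\la X^{\tau/2}$ twists, which again saves a power. \qed

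\section{Asymptotics for families of elliptic curves}

\subsection{Counting by conductor}

Let $\Sigma=(\Sigma_p)_p$ be a collection of nonempty sets of Kodaira symbols, with ${\rm I}_0,{\rm I}_1\in\Sigma_p$ for all large $p$. Let $\FF(\Sigma)$ be the set of curves whose symbol at each $p$ lies in $\Sigma_p$. The densities used in \S6.2 show that the local factors of $\mathfrak c(\Sigma)$ are finite, and equal $1+O(p^{-7/6})$ for large $p$. Theorem \ref{main} is a special case of the following result.

\begin{theorem}\label{large}
Let $\kappa<7/3$, and let $\mathcal G\subset\FF(\Sigma)\cap(\FF_\kappa\cup\FF_\cf)$. Suppose that, for every $M$, the set $\mathcal G$ contains all but finitely many curves of $\FF(\Sigma)$ with $H\le MC$. Then
\[
\#\{E\in\mathcal G:C(E)<X\}\sim\mathfrak c(\Sigma)X^{5/6}.
\]
\end{theorem}

\begin{proof}
Fix $M$, and put $\iota=\prod_p\iota_p=\Delta/C$. After rescaling $A$ by $X^{1/3}$ and $B$ by $X^{1/2}$, the conditions $H\le MC$ and $C<X$ become $\iota H\le M\Delta<M\iota$. In particular, the rescaled height is less than $M$.

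For $P\ge3$, the number of pairs of height below $MX$ with $p^2\mid\Delta\ne0$ for some $p>P$ is $O_M(X^{5/6}P^{-1/2})$; see \cite[Proposition 3.16]{BS} and \cite[\S6.3]{SSW}. For large $P$, every other pair lies in $U_p$ and has $\iota_p=1$ at all $p>P$. The conditions at $p\le P$ are locally constant off the null set $\Delta=0$. Counting lattice points in residue classes, and then letting $P\to\infty$, gives
\[
\lim_{X\to\infty}\frac{\#\{E\in\mathcal G:C<X,\ H\le MC\}}{X^{5/6}}
=\int_{\prod U_p}\Vol\{(A,B)\in\R^2:\iota H\le M\Delta<M\iota\}.
\]
By monotone convergence, the right side tends to $\Vol\{\Delta<1\}\int\iota^{5/6}=\mathfrak c(\Sigma)$ as $M\to\infty$. By Theorem \ref{unif}, the omitted curves number $O(X^{5/6}M^{-\theta})$.
\end{proof}

\subsection{Proof of Theorem \ref{rank}}

By Bhargava--Shankar \cite[Theorem 1.1]{BS}, the sum of $|\Sel_2(E)|$ over all curves of height at most $Y$ is $O(Y^{5/6})$. This accounts for the curves with $H\le C<X$. For $M=1,2,4,\dots$, consider the curves of our family with $C<X$ and $M<H/C\le2M$. By H\"older's inequality and Theorem \ref{unif}, the sum of $|\Sel_2(E)|^s$ over them is
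\[
\ll(MX)^{5s/6}\bigl(X^{5/6}M^{-\theta}\bigr)^{1-s}.
\]
Choose $s>0$ with $5s/6<\theta(1-s)$. The sum over $M$ is then $O(X^{5/6})$, and Theorem \ref{main} gives the bounded average. The assertion about ranks follows since $2^{{\rm rank}\,E(\Q)}\le|\Sel_2(E)|$. \qed

\end{document}
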